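# The Two-Phase Navier-Stokes Equations with Surface Tension for Reifenberg Flat Initial Interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, uniqueness and instantaneous smoothing for the two-phase Navier-Stokes equations with surface tension, assuming only that the initial drop is Reifenberg flat. Its boundary may be a fractal of infinite area. The dimension $n\ge2$, the densities and the viscosities are arbitrary, and the initial velocity is any solenoidal field in $L_2\cap L_p$ with $p>n$. The proof rests on maximal regularity, in anisotropic Besov-Morrey spaces, for the Stokes system with coefficients that jump across a moving Reifenberg flat interface. We also obtain solvability for large interfaces of critical Sobolev regularity and a continuation criterion that does not involve curvature.

## Introduction

Strong solutions of parabolic free boundary problems are usually constructed by writing the interface as a graph over a fixed smooth surface. The admissible initial data are then dictated by product estimates for the height function. A central example is the motion of a drop $\Omega(t)\subset\mathbb R^n$ with boundary $\Gamma(t)$ in a second viscous fluid:
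$$
\begin{aligned}
\rho(\partial_tu+u\cdot\nabla u)-\operatorname{div}(2\mu D(u))+\nabla q=0,\qquad \operatorname{div}u&=0&&\text{in }\mathbb R^n\setminus\Gamma(t),\\
[\![u]\!]=0,\qquad -[\![2\mu D(u)-q]\!]\nu_\Gamma=\sigma H_\Gamma\nu_\Gamma,\qquad V_\Gamma&=u\cdot\nu_\Gamma&&\text{on }\Gamma(t),\\
\Omega(0)=\Omega_0,\qquad u(0)&=u_0 .
\end{aligned}\tag{0.1}
$$
Here $D(u)$ is the symmetric gradient, $\nu_\Gamma$ the outer normal, $H_\Gamma=-\operatorname{div}_\Gamma\nu_\Gamma$, and $\sigma>0$. The coefficients $\rho,\mu$ equal $\rho_-,\mu_->0$ inside the drop and $\rho_+,\mu_+>0$ outside.

Local solvability for smooth data goes back to Denisova [6]. The $L_q$-theory of Prüss and Simonett [17] and of Köhne, Prüss and Wilke [14] admits initial interfaces of class $W^{3-2/q}_q$ with $q>n+2$. Köhne and Saal [15] developed their multiplication theorems in order to lower such thresholds. For small graphs they reached $q>(n+2)/2$, which means that the initial height function has Sobolev index
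$$3-\frac{n+1}{q}>1+\frac{2}{n+2}.$$
A ripple of small wavelength $R$ relaxes in a time proportional to $R$, so the critical index is $1$. The question behind these results is how rough the initial interface can be.

We show that it needs no derivatives at all. It suffices that, at every small scale, it be close to a hyperplane, which may turn from one scale to the next. This is Reifenberg's condition. Theorem 1.1 therefore covers

- all compact $C^1$ interfaces, and Lipschitz interfaces with small local constant;
- interfaces of class $W^{3-2/q}_q$ of any size, down to and including the critical value $q=(n+1)/2$, where the slope may be unbounded;
- snowflakes of Hausdorff dimension greater than $n-1$.

In the last case the surface energy is infinite, so that even the theory of varifold solutions [1, 9] does not apply.

Earlier results near the critical index mainly concern models without inertia. Matioc and Prokert [16] treat planar two-phase Stokes flow for graphs in $H^s$, $s>3/2$. Critical results for the Muskat and Peskin problems are found in [4, 10]. The closest result in spirit is due to Hershkovits [11], who solved the mean curvature flow from Reifenberg flat sets. His argument uses the locality of that flow and the maximum principle. System (0.1) has neither property, and the wrinkles of all scales contribute to the velocity at each point.

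We use a reference surface that moves: at time $t$ it is $\partial\Omega_0$ smoothed at scale $t$, by the construction of Hong and Wang [12] that is also used in [11]. We displace it by the time integral of the velocity, smoothed at the same scale, and describe only the remainder by a height function. The fluid is controlled by new estimates for the Stokes system with discontinuous density and viscosity, in which the interface enters only through its flatness.

Several of our tools are classical. Scale-invariant time weights are used for rough geometric flows in [13]. Comparison with coefficients that depend on one variable is used for the stationary Stokes system in [7]. Our maximal regularity argument combines the ideas of Da Prato and Grisvard [5] with freezing at the final time, as in [2]. Smoothness comes from the parameter trick of [3, 8].

Section 1 contains the statements. The two linear theorems are proved in Sections 2 and 3, and the non-linear theorem in Section 4. Section 5 gives applications, and the Appendix contains the geometric lemmas and the product estimates. We treat bounded drops and short times only. Corners with large angles and the limiting exponent $p=n$ are not covered.

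## 1. Notation and Main Results

Fix $n\ge2$, $n<p<\infty$, and $0<\theta\le 1/10$ with $3\theta\le n/p<1-2\theta$. Set
$$\alpha:=1-2\theta .$$
Unless stated otherwise, the constants in $\lesssim$ depend only on $n,p,\theta,\rho_\pm,\mu_\pm$. We write $[\cdot]_\alpha$ for the spatial Hölder seminorm, $\Delta^yf=f(\cdot+y)-f$, and $\mathcal If(t)=\int_0^tf(s)\,ds$. The Helmholtz projection is $\mathcal P$, and $\mathcal Q=1-\mathcal P$. We use $(\nabla v)_{ij}=\partial_jv_i$, and the divergence of a matrix acts on its second index. Finally, $\varphi_r=r^{-n}\varphi(\cdot/r)$ is a smooth radial mollifier, with $\varphi$ positive in $B_1$ and zero outside.

### 1.1. Reifenberg Flat Sets

An open set $\Omega$ is *$(\varepsilon,r_0)$-flat* if for all $x\in\partial\Omega$ and $0<r\le r_0$ there is a unit vector $e$ such that, for $y\in B_r(x)$,
$$(y-x)\cdot e<-\varepsilon r\ \Rightarrow\ y\in\Omega,\qquad (y-x)\cdot e>\varepsilon r\ \Rightarrow\ y\notin\Omega .$$
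Throughout, $\Omega_0$ is bounded and $(\varepsilon,r_0)$-flat, and $\Gamma_0=\partial\Omega_0$. The number $\varepsilon$ is small, and $T\le1$ is small in terms of $r_0$ and an upper bound for $|\Omega_0|$. The reference geometry is
$$\Omega^*_t:=\{\varphi_t*1_{\Omega_0}>1/2\},\qquad \Sigma_t:=\partial\Omega_t^*,\qquad \Sigma:=\bigcup_{0<t\le T}\{t\}\times\Sigma_t .$$
By Lemma A.1, $\Sigma$ is smooth. We denote by $\nu$ the outer normal of $\Sigma_t$, by $b$ its normal velocity vector, by $d$ the distance to $\Sigma_t$, and by $\Pi$ the nearest point projection. The set $L(t,r):=\{d\le r\}$ is the layer of width $r$.

### 1.2. Anisotropic Function Spaces

For $0<\kappa<1/2$ define the Morrey space $M_\kappa\subset L_2(\mathbb R^n)$ by
$$\|f\|_{M_\kappa}^2:=\sup_{x,\,R>0}\ \min\{R,r_0\}^{2\kappa-n}\int_{B_R(x)}|f|^2,\qquad M:=M_{3\theta},\quad M':=M_\theta .$$
We use the norms
$$\|v\|_{+,r}:=r^{-1}\|v\|_M+\|\nabla v\|_M,\qquad \|f\|_{-,r}:=\inf\{r\|f_0\|_M+\|G\|_M:\ f=f_0+\operatorname{div}G\},$$
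$$[G]_{\theta,M}:=\sup_{y\ne0}|y|^{-\theta}\|\Delta^yG\|_M,\qquad \|G\|_{E(t)}:=t^{-\theta/2}\|G\|_M+[G]_{\theta,M}.$$
With suprema over $0<t\le T$ and $0<r^2\le t/2$, we define Banach spaces of measurable functions of time by
$$
\begin{aligned}
\|G\|_{\mathbb E}&:=\sup t^\alpha\|G(t)\|_{E(t)},\\
\|U\|_{\mathbb T}&:=\sup t^\alpha\big(t^{-(1+\theta)/2}\|U(t)\|_M+r^{-1-\theta}\|U(t)-U(t-r^2)\|_M\big),\\
\|U\|_{\mathbb U}&:=\|U\|_{\mathbb T}+\|\nabla U\|_{\mathbb E},\\
\|m\|_{\mathbb M}&:=\sup t^\alpha\big(t^{-1-\theta/2}\|m(t)\|_{-,\sqrt t}+r^{-2-\theta}\|m(t)-m(t-r^2)\|_{-,r}\big).
\end{aligned}
$$
The velocity space $\mathbb U$ is a time-weighted Besov-Morrey space of order $1+\theta$ with anisotropy $(2,1)$, and $\mathbb M$ is the space for momenta. By Lemma A.3, elements of $\mathbb U$ are continuous, and
$$t^{\alpha/2}\|U(t)\|_\infty+t^\alpha[U(t)]_\alpha\lesssim\|U\|_{\mathbb U}.\tag{1.1}$$
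The second term is invariant under the capillary scaling $(t,x)\mapsto(\lambda t,\lambda x)$.

Calderón-Zygmund convolution operators are bounded on $M_\kappa$. To estimate on a ball, use the $L_2$-bound on the doubled ball and the kernel bound outside it. Hence $\mathcal P$ and $\mathcal Q$ are bounded on all the spaces above.

### 1.3. The Two-Phase Navier-Stokes Equations

A *solution* of (0.1) on $(0,T]$ is a pair $(\Omega,u)$ with the following properties.

1. $u\in\mathbb U$ is solenoidal.
2. The sets $\Omega(t)$ are bounded open sets of class $C^1$. Their boundaries form a compact $C^1$ evolving hypersurface with normal velocity $u\cdot\nu_\Gamma$ and with area integrable in time.
3. As $t\to0$, $\Gamma(t)\to\Gamma_0$ in Hausdorff distance and $1_{\Omega(t)}\to1_{\Omega_0}$ in $L_1$.
4. For all solenoidal $\phi\in C_c^\infty([0,T)\times\mathbb R^n)$, with $\rho_0$ the initial density,
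$$\int_0^T\!\!\int\big(\rho u\cdot\partial_t\phi+(\rho u\otimes u-2\mu D(u)):\nabla\phi\big)+\int\rho_0u_0\cdot\phi(0)=\sigma\int_0^T\!\!\int_{\Gamma(t)}\operatorname{div}_\Gamma\phi .\tag{1.2}$$

We call a solution *$\eta$-regular* if $\|u\|_{\mathbb U}\le\eta$ and, for all $t$ and $x\in\Gamma(t)$, the set $\Omega(t)$ is given in $B_t(x)$ by $y_n<g(y')$. Here $y$ are suitable orthonormal coordinates centred at $x$, and $\nabla g(0)=0$, $t^\alpha[\nabla g]_\alpha\le\eta$.

The substitution $u\mapsto\lambda u(\lambda^2t,\lambda x)$ multiplies $\sigma$ by $\lambda$ and preserves $\rho_\pm,\mu_\pm,\varepsilon$. Prescribing the value of $\sigma$ is therefore only a choice of units.

**Theorem 1.1.** *There are $\sigma_0,\eta,\varepsilon>0$, depending only on $n,p,\theta,\rho_\pm,\mu_\pm$, with the following property. Choose units such that $\sigma=\sigma_0$. Let $\Omega_0$ be bounded and $(\varepsilon,r_0)$-flat for some $r_0>0$, and let $u_0\in L_2\cap L_p$ be solenoidal. Then there is $T>0$, which depends on the data only through $r_0$ and upper bounds for $|\Omega_0|$ and $\|u_0\|_{L_2\cap L_p}$, such that:*

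*(a) Problem (0.1) has an $\eta$-regular solution on $(0,T]$.*

*(b) For $0<t<T$ its interface is $C^\infty$ in space and time, and $u$ and $\nabla q$ are $C^\infty$ up to the interface from either side.*

*(c) Every $\eta$-regular solution on $(0,T']$, $T'\le T$, with the same data coincides with it.*

**Remark 1.2.** (a) Neither $\Omega_0$ nor $u_0$ has to be close to an equilibrium, and no compatibility condition is imposed on $\Gamma_0$.

(b) The proof shows that $\Gamma(t)$ has area $O(t^{-\theta})$.

(c) The uniqueness class does not refer to a parametrization. It is analogous to the class of physical solutions in [11]. All the weights in its definition vanish at $t=0$, so a solution for which the unweighted norms are finite is $\eta$-regular on a short interval.

### 1.4. The Linear Problems

Let $\rho,\mu$ be the coefficients attached to an open set $\Omega$. For $\lambda\neq0$ with $|\arg\lambda|\le3\pi/4$ and $f\in H^{-1}$, let $v=R(\lambda)f\in H^1$ be the Lax-Milgram solution of
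$$\lambda\rho v-\operatorname{div}(2\mu D(v))+\nabla q=f,\qquad\operatorname{div}v=0.\tag{1.3}$$

**Theorem 1.3.** *Let $0<\kappa<1/2$, and form the norms $\|\cdot\|_{\pm,r}$ with $M_\kappa$. If $\Omega$ is $(\varepsilon,r_0/2)$-flat and $\varepsilon$ is small, then*
$$\|R(\lambda)f\|_{+,r}\le C\|f\|_{-,r},\qquad r=|\lambda|^{-1/2}.$$
*Here $\varepsilon$ and $C$ depend only on $n,\kappa,\rho_\pm,\mu_\pm$.*

Now let $\rho(t),\mu(t)$ be attached to $\Omega_t^*$. The Stokes operator, integrated in time, is
$$\mathcal AU:=\rho U-\mathcal I\operatorname{div}(2\mu D(U)).$$

**Theorem 1.4.** *For small $\varepsilon$ and $T$, the maps $\mathcal{PA}:\mathcal P\mathbb U\to\mathcal P\mathbb M$ and $1-\mathcal I\Delta:\mathbb U\to\mathbb M$ are isomorphisms whose inverses have norm $\lesssim1$. Moreover,*
$$\|U\|_{\mathbb U}\lesssim\|\mathcal{PA}U\|_{\mathbb M}+\|\mathcal QU\|_{\mathbb U},\qquad U\in\mathbb U.\tag{1.4}$$

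## 2. Proof of Theorem 1.3: Resolvent Estimates across a Flat Interface

Set $e(v):=|\lambda||v|^2+|\nabla v|^2$. In Steps 1 and 2, $\Omega$ is a half-space with normal $e_n$, and $v$ solves (1.3) with $f=0$ in $(-1,1)^n$, with $\int e(v)=1$. We show that
$$e(v)\lesssim1\quad\text{in }(-1/2,1/2)^n,\text{ uniformly in }\lambda.\tag{2.1}$$
All estimates in these steps are interior ones, and primes denote tangential components.

**Step 1.** Let $w,\pi$ be difference quotients of $v,q$ in a tangential direction $e_i$. They solve the same system, and $\|w\|_2\lesssim1$. Since $\pi$ is an average of translates of $\partial_iq$, equation (1.3) gives
$$\Big|\int\pi g\Big|\lesssim\Big(\int e(g)\Big)^{1/2}$$
for compactly supported $g\in H^1$. Test the equation for $w$ with $\zeta^2\bar w$, where $\zeta$ is a cut-off, and apply this bound to $g=2\zeta\nabla\zeta\cdot\bar w$. The inequalities of Korn and Young yield $\int\zeta^2e(w)\lesssim1$. By iteration, each tangential derivative of $v$ has local energy $\lesssim1$.

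**Step 2.** If a function and its normal derivative have all tangential derivatives in $L_2$, then the function is locally bounded. Since $\partial_nv_n=-\operatorname{div}'v'$, this gives
$$|\nabla'v|+|\nabla'^2v|+|\partial_nv_n|+|\lambda|^{1/2}|v_n|\lesssim1.$$

Put $K=1+|\lambda|^{1/2}$. By the equation and Step 1, each tangential derivative of $\nabla'q$ and its full gradient are $O(K)$ in $H^{-1}$. By Nečas' inequality these derivatives of $\nabla'q$ are $O(K)$ in $L_2$. The normal equation reads
$$\partial_n(q-2\mu\partial_nv_n)=-\lambda\rho v_n+\operatorname{div}'\big(\mu(\partial_nv'+\nabla'v_n)\big),$$
and its right-hand side has all tangential derivatives $O(K)$ in $L_2$. Hence $|\nabla'q|\lesssim K$.

For fixed $x'$ the tangential equations now take the form
$$\lambda\rho v'-\partial_n(\mu\partial_nv'+g_0)=g_1,\qquad |g_0|\lesssim1,\quad|g_1|\lesssim K,\quad\int e(v)\,dx_n\lesssim1 .$$
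For bounded $\lambda$, apply the one-dimensional Sobolev inequality to $|\lambda|^{1/2}v'$ and $\mu\partial_nv'+g_0$. This gives (2.1).

For large $\lambda$, test with $\omega^2\bar v'$, where $\omega=\zeta(x_n)\exp(-c|\lambda|^{1/2}|x_n-y|)$, $|y|\le1/2$, and $c$ is small. We obtain
$$\int\omega^2\big(|\lambda||v'|^2+|\partial_nv'|^2\big)dx_n\lesssim\int\omega^2dx_n+|\lambda|^{-1}\lesssim|\lambda|^{-1/2}.$$
The same Sobolev inequality on the interval of length $|\lambda|^{-1/2}$ around $y$ gives (2.1).

**Step 3.** Let $\Omega$ be as in the theorem and $v=R(\lambda)f$. Put $K_0=\|f\|_{-,r}$, and assume for now that $K_1=\|v\|_{+,r}$ is finite.

In a ball $B_R$ with $R\le r_0/4$, the coefficients agree with those of a half-space outside a slab of width $4\varepsilon R$. The slab is covered by $C\varepsilon^{1-n}$ balls of radius $\varepsilon R$. The integral of $e(v)$ over it is therefore $\lesssim\varepsilon^{1-2\kappa}R^{n-2\kappa}K_1^2$.

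Let $\tilde v\in v+H^1_0(B_R)$ solve the homogeneous system with the half-space coefficients. The energy estimate gives
$$\int_{B_R}e(v-\tilde v)\lesssim(\varepsilon^{1-2\kappa}K_1^2+K_0^2)R^{n-2\kappa}.$$
Apply (2.1), rescaled, to $\tilde v$. For small $\delta$ this yields
$$(\delta R)^{2\kappa-n}\int_{B_{\delta R}}e(v)\lesssim\delta^{2\kappa}K_1^2+\delta^{2\kappa-n}(\varepsilon^{1-2\kappa}K_1^2+K_0^2).$$
Balls of radius at least $\delta r_0/4$ are controlled by the global estimate $\int e(v)\lesssim r_0^{n-2\kappa}K_0^2$. Choosing first $\delta$ and then $\varepsilon$ small, we obtain $K_1\le CK_0$.

**Step 4.** This a priori estimate is uniform along the segment from $(\rho_\pm,\mu_\pm)$ to $\rho=\mu=1$. At that endpoint $R(\lambda)=(\lambda-\Delta)^{-1}\mathcal P$, and $K_1$ is finite by Calderón-Zygmund theory. The method of continuity gives a solution with finite $K_1$ for the original coefficients. By uniqueness in $H^1$ it is $R(\lambda)f$. ∎

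## 3. Proof of Theorem 1.4: Maximal Regularity with a Moving Interface

Lemma A.3 shows that $\mathcal A:\mathbb U\to\mathbb M$ is bounded. It therefore suffices to prove (1.4) for solenoidal $U$. Put $m=\mathcal{PA}U$ and
$$K:=\|m\|_{\mathbb M}+T^{\theta/2}\|U\|_{\mathbb U}.$$

**Step 1.** Fix $t$ and freeze the coefficients at $\rho=\rho(t)$, $\mu=\mu(t)$. Let
$$\mathsf S(\tau)=\frac1{2\pi i}\int e^{\lambda\tau}R(\lambda)\,d\lambda$$
be the associated analytic semigroup, with the usual contour in $|\lambda|\ge1/\tau$. Set
$$\|v\|_{*,r}:=\|v\|_{+,r}+\sup_y\,(r/|y|)^{2\theta}\|\Delta^y\nabla v\|_M .$$
We claim that
$$\|\mathsf S^{(k)}(r^2)f\|_{*,r}\lesssim r^{-2-2k}\|f\|_{-,r},\qquad k=0,1,\quad r^2\le T.\tag{3.1}$$
With $\|\cdot\|_{+,r}$ on the left, this holds for every $k$ by Theorem 1.3 and Lemma A.1.

Normalize the right-hand side of (3.1) to $1$. Put $v=\mathsf S^{(k)}(r^2)f$ and $g=r^{-2}v-\mathsf S^{(k+1)}(r^2)f$. Then $v=R(r^{-2})(\rho g)$ and $\|g\|_{+,r}\lesssim r^{-2}$. Morrey's embedding gives $\|g\|_\infty\lesssim r^{-1-3\theta}$. Using this bound on balls of radius less than $r$, and $\|g\|_M\lesssim r^{-1}$ on larger balls, we get $\|g\|_{M'}\lesssim r^{-1-2\theta}$. Theorem 1.3 in $M'$ now gives
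$$r^{-1}\|v\|_{M'}+\|\nabla v\|_{M'}\lesssim r^{-2\theta}.$$
Finally,
$$\Delta^yv=R(r^{-2})\Big[\rho\Delta^yg+\Delta^y\rho\,(g-r^{-2}v)(\cdot+y)+\operatorname{div}\big(2\Delta^y\mu\,D(v)(\cdot+y)\big)\Big].$$
The differences $\Delta^y\rho$ and $\Delta^y\mu$ are supported in $L(t,|y|)$. For $|y|\le r$, Lemma A.2(b) shows that the bracket has $\|\cdot\|_{-,r}$-norm $\lesssim(|y|/r)^{2\theta}$. This proves (3.1), the case $|y|>r$ being trivial.

**Step 2.** Modulo gradients, and for $s\le t$, we have $\rho(t)U(s)-\operatorname{div}\int_0^s2\mu(t)D(U)=\tilde m(s)$, where
$$\tilde m(s):=m(s)+(\rho(t)-\rho(s))U(s)-\operatorname{div}\int_0^s2(\mu(t)-\mu(s'))D(U(s'))\,ds'.$$
The coefficients at times $s$ and $t$ differ only in $L(t,t-s)$. By (1.1), Lemma A.2(c) and Lemma A.3(a),
$$
\begin{aligned}
\|\tilde m(t)-\tilde m(t-r^2)\|_{-,r}&\lesssim t^{-\alpha}\big(r^{2+\theta}\|m\|_{\mathbb M}+r^{2+2\theta}\|U\|_{\mathbb U}\big),&&r^2\le t/2,\\
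\|\tilde m(s)\|_{-,\sqrt t}&\lesssim t^{1/2}s^{(1+\theta)/2-\alpha}\|m\|_{\mathbb M}+t^{1+\theta}s^{-\alpha}\|U\|_{\mathbb U},&&s\le t .
\end{aligned}
$$
Differentiating Duhamel's formula for $\mathcal IU$ gives
$$U(t)=\mathsf S(t)\tilde m(t)+\int_0^t\mathsf S'(t-s)\big(\tilde m(s)-\tilde m(t)\big)ds.\tag{3.2}$$
Split the integral at $t/2$, and substitute $s=t-r^2$ in the upper part. By (3.1), and since $\alpha<1$,
$$U(t)=v_{\sqrt t}+\int_0^{\sqrt{t/2}}v_r\,\frac{dr}r,\qquad\|v_r\|_{*,r}\lesssim Kr^\theta t^{-\alpha}.$$
As $\int_0^\infty r^\theta\min\{1,(|y|/r)^{2\theta}\}\,dr/r\lesssim|y|^\theta$, we conclude that
$$t^{-(1+\theta)/2}\|U(t)\|_M+\|\nabla U(t)\|_{E(t)}\lesssim Kt^{-\alpha}.\tag{3.3}$$

**Step 3.** Let $s=t-r^2\ge t/2$ and $v=U(t)-U(s)$. Then
$$v=R(r^{-2})\Big[r^{-2}\big(\tilde m(t)-\tilde m(s)\big)+\operatorname{div}\Big(2\mu(t)\Big(r^{-2}\!\int_s^tD(U)-D(v)\Big)\Big)\Big].$$
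By Step 2, (3.3) and Lemma A.3, the bracket has $\|\cdot\|_{-,r}$-norm $\lesssim Kr^\theta t^{-\alpha}$. Hence $\|v\|_M\lesssim Kr^{1+\theta}t^{-\alpha}$. Altogether $\|U\|_{\mathbb U}\lesssim K$, and (1.4) follows for small $T$.

**Step 4.** If $\rho=\mu=1$, then $\tilde m=m$. Formula (3.2) then defines a solution for each $m\in\mathcal P\mathbb M$, and Steps 2 and 3 show that it lies in $\mathbb U$. The same argument applies to $1-\mathcal I\Delta$. For general coefficients, surjectivity follows from (1.4) by the method of continuity. ∎

## 4. Proof of Theorem 1.1: The Two-Phase Navier-Stokes Equations

We use an auxiliary large number $N$ and choose the parameters in the order
$$N,\quad\sigma=\sigma_0\le1,\quad\eta,\quad\varepsilon,\quad T.$$
We write $o(1)$ for any quantity bounded by $C(N^{-c}+\sigma^c)+C(N,\sigma)(\varepsilon^c+T^c)$, where $c,C>0$ are independent of these parameters. The auxiliary spaces $\mathbb A$, $\mathbb B$, $\mathbb F$ are defined before Lemma A.3.

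### 4.1. Preliminaries

For continuous $g$ and continuously differentiable $h$ on $\Sigma$, put
$$\|g\|_{\mathbb G}:=\sup_t\big(\|g(t)\|_\infty+t^\alpha[g(t)]_\alpha\big),\qquad\|h\|_{\mathbb H}:=\|\dot h\|_{\mathbb G}+\sigma\|\nabla_\Sigma h\|_{\mathbb G}+\|h/t\|_{\mathbb G}.$$
The dot denotes the derivative along $(1,b)$. Let $\zeta\in C_c^\infty(-1,1)$ equal $1$ near $0$. The two parts of the displacement are
$$\mathcal YU(t):=\varphi_t*\mathcal IU(t),\qquad\mathcal Eh:=\zeta(d/t)\,(h\nu)\circ\Pi .$$
For a matrix field $B$ on $\Sigma$ with $B\nu=0$, define the surface force $\mathcal TB$ by
$$\langle\mathcal TB(t),\phi\rangle:=-\int_{\Sigma_t}B:\nabla\phi .$$

**Lemma 4.1.** *(a) $\mathcal TB=\operatorname{div}G$, where $G$ satisfies (A.1) with $K\lesssim\|B\|_{\mathbb G}$. In particular $\|\mathcal TB\|_{\mathbb F}\lesssim\|B\|_{\mathbb G}$.*

*(b) $\|\mathcal T(\mathrm{Id}-\nu\otimes\nu)\|_{\mathbb F}\lesssim\varepsilon^\theta$.*

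*(c) We have $\|\partial_t\mathcal YU\|_{\mathbb G}\lesssim\|U\|_\infty$ and*
$$\|\nabla\mathcal YU\|_{\mathbb A}+\|\partial_t\mathcal YU\|_{\mathbb B}+\|U-\partial_t\mathcal YU\|_{\mathbb G}\lesssim\|U\|_{\mathbb U},\qquad\|\nabla\mathcal Eh\|_{\mathbb A}+\|\partial_t\mathcal Eh\|_{\mathbb B}\lesssim\sigma^{-1}\|h\|_{\mathbb H}.$$

*Proof.* (a) Since $B\nu=0$, we have $B:\nabla\phi=\sum B_{ij}\nu_k(\nu_k\partial_j-\nu_j\partial_k)\phi_i$. Let $g$ be a Whitney extension of $B_{ij}\nu_k$, multiplied by $\zeta(d/t)$. Then $|\nabla g|+d|\nabla^2g|\lesssim\|B\|_{\mathbb G}\,t^{-\alpha}d^{\alpha-1}$, and
$$\int_{\Sigma_t}g(\nu_k\partial_j-\nu_j\partial_k)\phi_i=\int_{\Omega_t^*}(\partial_kg\,\partial_j\phi_i-\partial_jg\,\partial_k\phi_i).$$

(b) Let $\chi=1_{\Omega_t^*}$ and $\tilde H=\zeta(d/t)H_\Sigma\circ\Pi$. Then $|\tilde H|+t|\nabla\tilde H|\lesssim\varepsilon/t$, and the force equals $\chi\nabla\tilde H-\nabla(\chi\tilde H)$. Lemma A.2(b) gives $t\|\chi\nabla\tilde H\|_M\lesssim\varepsilon t^{\theta-\alpha}$, and $\chi\tilde H$ satisfies (A.1) with $K\lesssim\varepsilon$. Now use (a) and Lemma A.4(b).

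(c) We have
$$\partial_t\mathcal YU=\varphi_t*U+\partial_t\varphi_t*\mathcal IU,\qquad\partial_t\varphi_t=-\operatorname{div}(t^{-1}x\varphi_t),$$
which gives the first bound. If $\|U\|_{\mathbb U}=1$, then $\|\nabla\mathcal IU(t)\|_{E(t)}+[\mathcal IU(t)]_\alpha\lesssim t^{2\theta}$. This and $U\in\mathbb B$ give the required Morrey bounds. Since derivatives of $\varphi_t$ have mean zero, we also have
$$|U-\partial_t\mathcal YU|\lesssim1,\qquad|\nabla^k\mathcal YU|+t|\nabla^k\partial_t\mathcal YU|\lesssim t^{1-k}\quad(k=1,2).$$
These give the remaining bounds for $\mathcal Y$.

Let $\|h\|_{\mathbb H}=\sigma$, and let $a$ be $\nabla\mathcal Eh$ or $\partial_t\mathcal Eh$. Then $\|a\|_\infty+t^\alpha[a]_\alpha\lesssim1$, and $a$ is supported in $L(t,t)$. Lemma A.2(b) gives $\|a\|_M\lesssim t^{3\theta}$ and $[a]_{\theta,M}\lesssim t^{2\theta}$. The time regularity of $\nabla\mathcal Eh$ follows from Lemma A.5(a) in local charts. ∎

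### 4.2. The Linearized Interface Equation

Put $\mathcal CU:=(U-\partial_t\mathcal YU)\cdot\nu$ on $\Sigma$. For $h\in\mathbb H$, let $U_h\in\mathcal P\mathbb U$ solve
$$\mathcal{PA}U_h=\sigma\,\mathcal{PIT}(\nu\otimes\nabla_\Sigma h),$$
and set $\mathcal Kh:=\mathcal CU_h$. Theorem 1.4 and Lemma 4.1 give $\|U_h\|_{\mathbb U}+\|\mathcal Kh\|_{\mathbb G}\lesssim\|h\|_{\mathbb H}$.

**Proposition 4.2.** *The map $h\mapsto\dot h-\mathcal Kh$ is an isomorphism from $\mathbb H$ onto $\mathbb G$. Its inverse is bounded independently of $\sigma$.*

*Proof.* Choose $\omega\in C_c^\infty(-1,1)$ with $\sum_k\omega(s-k)^2=1$. For $j=(k,l)\in\mathbb Z\times\mathbb Z^n$ put $\ell_k=e^{N(k+1)}$ and
$$\xi_j(t,x):=\omega(N^{-1}\log t-k)\prod_{i=1}^n\omega(x_i/\ell_k-l_i).$$
Then $\sum\xi_j^2=1$, $t|\partial_t\xi_j|\lesssim1/N$, and $|\nabla^i\xi_j|\lesssim t^{-i}$. Let $\tilde\xi_j(x)$ be a cut-off for the doubled cube that equals $1$ on $\operatorname{supp}\xi_j$. At each time, the doubled cubes that occur have overlap bounded independently of $N$.

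If $\operatorname{supp}\xi_j$ meets $\Sigma$, Lemma A.1 with $R=R(N)$ provides a chart $x_n=\psi_j(t,x')$ that covers the doubled cube for the relevant times. For small $\varepsilon$, the norms of $\mathbb G$ and $\mathbb H$ are uniformly equivalent to their flat versions in this chart, and $\dot h=\partial_th+o(1)\|h\|_{\mathbb H}$. In each chart we write
$$\Lambda=(-\Delta')^{1/2},\qquad c_0=\frac1{2(\mu_++\mu_-)} .$$

**Step 1.** Let $h_j$ be supported in $\operatorname{supp}\xi_j$, with $\|h_j\|_{\mathbb H}\le1$, and let $h=\sum h_j$. We claim that
$$\mathcal Kh=-c_0\sigma\sum_j\tilde\xi_j\Lambda h_j+o(1)\quad\text{in }\mathbb G.\tag{4.1}$$

In flat coordinates $y$, put $f_j=-c_0\sigma\Lambda h_j$, $g_j=e^{-|y_n|\Lambda}f_j$, and
$$V_j=g_je_n-y_n\nabla g_j,\qquad q_j=-2\mu\partial_ng_j,\qquad S_j=2\mu D(V_j)-q_j\mathrm{Id}=2\mu(\partial_ng_j\,\mathrm{Id}-y_n\nabla^2g_j).$$
Then $\operatorname{div}V_j=0$, and $V_j=f_je_n$ on $\{y_n=0\}$. The stress $S_j$ is divergence free in each half-space, and its tractions on the two sides are $\mp2\mu_\pm\Lambda f_j\,e_n$. Consequently
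$$-\operatorname{div}S_j=\sigma\Delta'h_j\,e_n\,\delta_{\{y_n=0\}},\tag{4.2}$$
first for smooth $h_j$ and then in general by mollification. Lemma A.5(a) and the bounds for the Poisson kernel give
$$|V_j|\lesssim\sigma^\alpha,\qquad|\nabla^iV_j|+|\nabla^{i-1}q_j|\lesssim|y_n|^{-i}\min\{\sigma^\alpha,(|y_n|/t)^\alpha\}\quad(i=1,2).\tag{4.3}$$

Now substitute $y=(x',x_n-\psi_j)$, so that $|y_n|$ is comparable to $d$. With $\zeta_j=\tilde\xi_j\,\zeta(y_n/t)$, define
$$U^\sharp=\sum\zeta_jV_j(y),\qquad q^\sharp=\sum\zeta_jq_j(y),\qquad\mathcal R=-\operatorname{div}\big(2\mu D(U^\sharp)-q^\sharp\mathrm{Id}\big)-\sigma\mathcal T(\nu\otimes\nabla_\Sigma h).$$
By (4.3) and Lemmas A.4(a) and 4.1(a), $\mathcal R=\operatorname{div}G$ with $\|G(t)\|_M\lesssim t^{\theta-\alpha}$.

Under the substitution, (4.2) becomes $-\operatorname{div}(S_j(y)(\nabla y)^{-\mathsf T})=\sigma\mathcal TB_j$, where
$$B_j=(1+|\nabla'\psi_j|^2)^{-1/2}\,e_n\otimes(\nabla'h_j,\ \nabla'h_j\cdot\nabla'\psi_j),\qquad\sigma\|B_j-\nu\otimes\nabla_\Sigma h_j\|_{\mathbb G}=o(1).$$
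Hence we also have
$$\mathcal R=f_0+\operatorname{div}G',\qquad f_0=-\sum S_j(y)(\nabla y)^{-\mathsf T}\nabla\zeta_j .$$
The field $G'$ consists of terms $\mu V_j\otimes\nabla\zeta_j$ and their transposes, terms with a factor $\nabla'\psi_j$, and the contribution of $B_j-\nu\otimes\nabla_\Sigma h_j$. It satisfies (A.1) with $K=o(1)$, and so does $\operatorname{div}U^\sharp$. Summing (4.3) over the dyadic layers $d\sim s$, we obtain
$$t\|f_0\|_M\lesssim\sum_ss^{3\theta-1}\min\{\sigma^\alpha,(s/t)^\alpha\}\lesssim\sigma^\theta t^{\theta-\alpha}.$$
Lemma A.4(b) therefore gives $\|\mathcal R\|_{\mathbb F}=o(1)$.

The inertia of $U^\sharp$ is negligible. Indeed, $U^\sharp$ is bounded and supported in $L(t,Ct)$, and $\|U^\sharp(t)-U^\sharp(t-\tau)\|_\infty\lesssim(\tau/t)^\alpha$ by Lemma A.5(a). Thus $\|U^\sharp\|_{\mathbb T}\lesssim T^{(1+\theta)/2}$, and
$$\|\rho U^\sharp\|_{\mathbb M}+\|\mathcal QU^\sharp\|_{\mathbb U}=o(1).$$
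Since $\mathcal{PA}(U^\sharp-U_h)=\mathcal P(\rho U^\sharp+\mathcal{IR})$, estimate (1.4) gives $\|U^\sharp-U_h\|_{\mathbb U}=o(1)$. Finally, $\|U^\sharp\|_\infty\lesssim\sigma^\alpha$ and Lemma 4.1(c) give $\mathcal CU^\sharp=\sum\tilde\xi_jf_j+o(1)$. This proves (4.1).

**Step 2.** Let $\|g\|_{\mathbb G}=1$. Using Lemma A.5(c), set
$$h=\sum_j\xi_j(\partial_t+c_0\sigma\Lambda)^{-1}(\xi_jg).$$
Then $\|h\|_{\mathbb H}\lesssim1$. The commutator of $\xi_j$ with $\partial_t$ is $o(1)$, and so is its commutator with $\sigma\Lambda$, by Lemma A.5(b). Hence (4.1) gives $\dot h-\mathcal Kh=g+o(1)$. A Neumann series yields a bounded right inverse.

**Step 3.** Let $\|h\|_{\mathbb H}=1$ and fix an index $i$. Apply (4.1) to the families $(\xi_j^2h)_j$ and $(\xi_i\xi_j^2h)_j$. Lemma A.5(b) gives $\xi_i\mathcal Kh=\mathcal K(\xi_ih)+o(1)$. Next apply (4.1) to the single function $\xi_ih$, and remove $\tilde\xi_i$ by the same commutator estimate. We obtain
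$$(\partial_t+c_0\sigma\Lambda)(\xi_ih)=\xi_i(\dot h-\mathcal Kh)+o(1).$$
Therefore $1\lesssim\sup_i\|\xi_ih\|_{\mathbb H}\lesssim\|\dot h-\mathcal Kh\|_{\mathbb G}+o(1)$, which proves injectivity. ∎

### 4.3. Existence

**Step 1.** We look for the pressure gradient in the form $(\partial_t-\Delta)w$, where $w$ is a gradient with the same regularity as $u$. That is, we solve
$$\partial_t(\rho u+w)+\operatorname{div}\big(\rho u\otimes u-2\mu D(u)-\nabla w\big)=\sigma H_\Gamma\nu_\Gamma\delta_\Gamma,\qquad\mathcal Qu=\mathcal Pw=0,\tag{4.4}$$
with initial value $\rho_0u_0$ for $\rho u+w$.

For $z=(U,W,h)\in\mathbb X:=\mathbb U\times\mathbb U\times\mathbb H$ define
$$Z=\mathcal YU+\mathcal Eh,\qquad X=\mathrm{id}+Z,\qquad F=\nabla X,\qquad J=\det F,\qquad A=JF^{-1}.$$
If $\|z\|_{\mathbb X}\le c\sigma$ with $c$ small, then each $X(t)$ is a diffeomorphism of $\mathbb R^n$. We set
$$\Omega(t)=X(t,\Omega_t^*),\qquad u=U\circ X^{-1},\qquad w=W\circ X^{-1}.$$
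With $\rho,\mu$ attached to $\Omega^*_t$ and $\hat\nu=A^{\mathsf T}\nu/|A^{\mathsf T}\nu|$, put
$$
\begin{aligned}
\Xi&=\mu(\nabla UF^{-1}+F^{-\mathsf T}\nabla U^{\mathsf T})+\nabla WF^{-1}-\rho U\otimes U+(\rho U+W)\otimes\partial_tZ,\\
B(F)&=|A^{\mathsf T}\nu|\,(\mathrm{Id}-\hat\nu\otimes\hat\nu)F^{-\mathsf T}.
\end{aligned}
$$
Note that $B(F)\nu=0$. By the Piola transformation, (4.4) and the kinematic condition become
$$
\begin{aligned}
J(\rho U+W)-\mathcal I\operatorname{div}(\Xi A^{\mathsf T})-\sigma\mathcal{IT}B(F)&=\rho_0u_0,\\
\mathcal Q(AU)+\mathcal P(F^{\mathsf T}W)&=0,\\
(\partial_tZ+Fb-U)\cdot A^{\mathsf T}\nu&=0\quad\text{on }\Sigma .
\end{aligned}\tag{4.5}
$$
We denote the left-hand side by $\mathcal N(z)$.

**Step 2.** The map $\mathcal N$ is analytic from the ball $\|z\|_{\mathbb X}<c\sigma$ into $\mathbb Y:=\mathbb M\times\mathbb U\times\mathbb G$, with bounds that depend on $\sigma$ but not on $\varepsilon$ or $T$.

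Indeed, $J$, $A$ and $F^{-1}$ are power series in $\nabla Z\in\mathbb A$, and $B(F)$ is a power series in the algebra $\mathbb G$. Lemmas A.3 and 4.1 then handle the first line of (4.5).

In the second line, $AU$ and $F^{\mathsf T}W$ lie in $\mathbb T$. The gradients of their projections are singular integrals of
$$\operatorname{div}(AU)=\sum_{i,j} A_{ij}\partial_iU_j,\qquad\partial_i(F^{\mathsf T}W)_j-\partial_j(F^{\mathsf T}W)_i=\sum_k(F_{kj}\partial_iW_k-F_{ki}\partial_jW_k),$$
and these expressions lie in $\mathbb E$.

In the third line, $\partial_tZ-U=\dot h\nu+h\dot\nu-(U-\partial_t\mathcal YU)$ lies in $\mathbb G$.

**Step 3.** Define
$$\mathcal Lz:=\big(\mathcal AU+(1-\mathcal I\Delta)W-\sigma\mathcal{IT}(\nu\otimes\nabla_\Sigma h),\ \ \mathcal QU+\mathcal PW,\ \ \dot h-\mathcal CU\big).$$
This is an isomorphism $\mathbb X\to\mathbb Y$ with $\|\mathcal L^{-1}\|\lesssim1$, as the components can be solved in turn. The second one determines $\mathcal QU$ and $\mathcal PW$. Applying $\mathcal P$ to the first and using Theorem 1.4 determines $U-U_h$. The third then determines $h$, by Proposition 4.2. Applying $\mathcal Q$ to the first finally determines $\mathcal QW$.

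On $\Sigma$ we have $\nabla\mathcal Eh=\nu\otimes\nabla_\Sigma h+h\nabla_\Sigma\nu$. Direct differentiation gives $B'(\mathrm{Id})[\nu\otimes a]=\nu\otimes a$ for $a\perp\nu$. The contributions of $\nabla\mathcal YU$ and $h\nabla_\Sigma\nu$ to the surface force carry the factor $\sigma$, and $\|b\|_{\mathbb G}\lesssim\varepsilon$. Together with Lemma 4.1(b), this gives
$$\|\mathcal N'(0)-\mathcal L\|\lesssim\sigma+\varepsilon/\sigma,\qquad\|\mathcal N(0)\|_{\mathbb Y}\lesssim\varepsilon^\theta .$$
We now fix $\sigma=\sigma_0$ small. Then there is $\delta>0$, independent of small $\varepsilon$ and $T$, such that
$$\|1-\mathcal L^{-1}\mathcal N'(z)\|\le1/2\qquad\text{for }\|z\|_{\mathbb X}\le\delta.\tag{4.6}$$

**Step 4.** Let $f=\rho_0u_0$, and write $f=\varphi_r*f+\operatorname{div}(k_r*f)$ with the kernel $k_r$ from Lemma A.2. The embedding $L_2\cap L_{n/(3\theta)}\subset M$ and Young's inequality give
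$$\|f\|_{-,r}\le C(r_0)\,r^{1+3\theta-n/p}\|u_0\|_{L_2\cap L_p},\qquad r\le1 .$$
Hence $\|\rho_0u_0\|_{\mathbb M}\le C(r_0)T^{(\alpha-n/p)/2}\|u_0\|_{L_2\cap L_p}$, which tends to zero with $T$. By the contraction principle, (4.5) has exactly one solution with $\|z\|_{\mathbb X}\le\delta$. It satisfies
$$\|z\|_{\mathbb X}\lesssim\varepsilon^\theta+\|\rho_0u_0\|_{\mathbb M}.\tag{4.7}$$

The first line of (4.5) has the form $J(\rho U+W)=\rho_0u_0+\operatorname{div}\mathcal IG$ with $G\in L_1((0,T),L_2)$. For a test function $\phi$, the composition $\phi\circ X$ is $C^1$ for $t>0$ and uniformly Lipschitz in $x$. Its time derivative is $O(t^{-\alpha/2})$, and it tends to $\phi(0)$ uniformly as $t\to0$. Testing with it gives (4.4), including the initial value. For solenoidal $\phi$ the terms with $w$ vanish, and (1.2) follows.

The convergence to $\Omega_0$ follows from $X(t)\to\mathrm{id}$ and Lemma A.1. The area bound $O(t^{-\theta})$ follows from Lemma A.2(a). For any given $\eta$, Lemmas A.1 and A.3(d) and estimate (4.7) show that the solution is $\eta$-regular once $\varepsilon$ and $T$ are small. This proves (a).

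### 4.4. Smoothness

Consider smooth vector fields $Y=\omega(t)\partial_t+v(t,x)\cdot\nabla$, with $\omega$ and $v$ compactly supported in $(0,T)$ and $(0,T)\times\mathbb R^n$. We require that, in the coordinates $((t,\Pi x),\pm d/t)$ on $\{d\le t\}$, the field $Y$ be the lift of a vector field on $\Sigma$. Such fields span each tangent space of $\Sigma$ for $0<t<T$.

Take finitely many of them. Let $\Psi_a(t,x)=(\tau_a(t),\Psi'_a(t,x))$ be the composition of their flows, with small time parameters $a=(a_1,\dots,a_k)$. Put $z^a=z\circ\Psi_a$. For small $a$ we have $\|z^a\|_{\mathbb X}\lesssim\|z\|_{\mathbb X}$, so $\|z^a\|_{\mathbb X}<\delta$ by (4.7). Moreover,
$$X\circ\Psi_a=\Psi'_a+\mathcal Y_aU^a+\zeta(d/t)\big(h^a\,(\nu\circ\Psi_a)\big)\circ\Pi,$$
where
$$\mathcal Y_aV(t,x)=\int_0^t\!\!\int\varphi_{\tau_a(t)}\big(\Psi_a'(t,x)-\Psi_a'(s,y)\big)V(s,y)\,|\det D\Psi_a(s,y)|\,dy\,ds .$$
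For small $t$ this operator equals $\mathcal Y$. For the remaining times its kernel is smooth in all variables including $a$, has bounded derivatives, and is supported where $|x-y|$ is bounded. Thus $\mathcal Y_a$ depends smoothly on $a$ in the operator norms of Lemma 4.1(c).

The map $X\circ\Psi_a$ parametrizes the same flow with a different clock. Hence $z^a$ solves (4.5) with $X$ replaced by the expression above and with the factor $\tau_a'$ inserted in three places: before $B(F)$, before the terms of $\Xi$ that do not contain $\partial_tZ$, and before $U$ in the third line. The resulting map $\mathcal N(a,z)$ is smooth, and $\mathcal N(0,\cdot)=\mathcal N$. By (4.6) it is injective on the ball of radius $\delta$ for small $a$. The implicit function theorem now shows that $a\mapsto z^a\in\mathbb X$ is smooth.

Evaluating at points, we see that $h$, $X$ and $U|_\Sigma$ are smooth. So are $\Gamma$ and $u|_\Gamma$. We also obtain $Y^kU,Y^kW\in\mathbb U$ for all $k$, and we may take $\omega=1$ on any compact time interval. In each phase, $u$ and its derivatives along $X_*Y$ therefore solve stationary Stokes systems with smooth Dirichlet data, with the time derivatives placed on the right-hand side. Standard elliptic regularity and induction give (b).

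### 4.5. Uniqueness

Let $(\Omega,u)$ be $\eta$-regular on $(0,T']$. All preceding estimates hold with $T'$ in place of $T$, so it suffices to represent $(\Omega,u)$ by a solution of (4.5) with $\|z\|_{\mathbb X}\le\delta$. Constants may now depend on $\sigma_0$, and we assume $\varepsilon\le\eta$. Let $C_0$ bound the constants in (1.1) and Lemma A.3(d).

**Step 1.** The ball $\mathcal B=\{\|U\|_{\mathbb U}\le C_0\eta\}$ is convex, and it is compact for locally uniform convergence on $(0,T']\times\mathbb R^n$. For small $\eta$, the map $U\mapsto u\circ(\mathrm{id}+\mathcal YU)$ sends $\mathcal B$ continuously into itself. The Schauder-Tychonoff theorem provides a fixed point $U^0$.

Since $|\mathcal YU^0-\mathcal IU^0|\lesssim\eta t$, the curves $y(t)=x+\mathcal IU^0(t,x)$ satisfy $|y'-u(t,y)|\lesssim\eta$. Let $\tilde y$ be an exact trajectory of $u$, and let $\beta=\sup_{s\le t}|y(s)-\tilde y(s)|$. By (1.1),
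$$\beta\le|x-\tilde y(0)|+C\eta(t+\beta^\alpha t^{1-\alpha}),\qquad\text{hence}\qquad\beta\lesssim|x-\tilde y(0)|+\eta t .$$

The field $(1,u)$ is tangent to $\Gamma$, and $\|u(t)\|_\infty$ is integrable. By Peano's theorem, each point of $\Gamma(t)$ is joined to a point of $\Gamma_0$ by a trajectory in $\Gamma$. The converse holds by the Hausdorff convergence and the Arzelà-Ascoli theorem. The Hausdorff distance between $\Sigma_t$ and $\Gamma_0$ is $\lesssim\varepsilon t$. It follows that
$$\operatorname{dist}_H\big((\mathrm{id}+\mathcal YU)(\Sigma_t),\,\Gamma(t)\big)\lesssim\eta t\tag{4.8}$$
for $U=U^0$. The same then holds for every $U$ in the compact convex set
$$\mathcal B':=\{U\in\mathcal B:\ |U-U^0|\le C_0\eta\}.$$

**Step 2.** Let $U\in\mathcal B'$. On balls of radius comparable to $t$, both surfaces in (4.8) are graphs with rescaled $C^{1,\alpha}$-norm $\lesssim\eta$. Their tangent planes at nearby points therefore differ by $O(\eta)$. The implicit function theorem gives a unique small $h\in C^1(\Sigma)$ such that $X=\mathrm{id}+\mathcal YU+\mathcal Eh$ maps $\Sigma_t$ onto $\Gamma(t)$, and
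$$\|h/t\|_{\mathbb G}+\|\nabla_\Sigma h\|_{\mathbb G}\lesssim\eta .$$
As both sets are bounded, $X$ also maps $\Omega^*_t$ onto $\Omega(t)$.

For small $\eta$ we have $|X-\mathrm{id}-\mathcal YU^0|\le t$, so (1.1) gives $|u\circ X-U^0|\le C_0\eta$. The kinematic condition is the third line of (4.5) with $u\circ X$ in place of the explicit term $U$. Since $\|u\circ X-\partial_t\mathcal YU\|_{\mathbb G}\lesssim\eta$, it yields $\|\dot h\|_{\mathbb G}\lesssim\eta$. Lemmas 4.1(c) and A.3(d) now show that $u\circ X\in\mathcal B'$.

The map $U\mapsto u\circ X$ is continuous on $\mathcal B'$, so it has a fixed point. For this fixed point, the third line of (4.5) holds, $\mathcal Q(AU)=0$, and $\|U\|_{\mathbb U}+\|h\|_{\mathbb H}\lesssim\eta$.

**Step 3.** With $U$ and $h$ fixed, the first line of (4.5) is a linear equation for $W$. Its operator is a small perturbation of $1-\mathcal I\Delta$, so it has a solution with
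$$\|W\|_{\mathbb U}\lesssim\eta+\varepsilon^\theta+\|\rho_0u_0\|_{\mathbb M}.$$
As in Subsection 4.3, $w=W\circ X^{-1}$ satisfies the momentum equation in (4.4). Subtracting (1.2), we find that $\mathcal Pw\in L_1((0,T'),L_2)$ solves the heat equation with zero initial value. Hence $\mathcal Pw=0$, which means $\mathcal P(F^{\mathsf T}W)=0$.

Thus $(U,W,h)$ solves (4.5), and its norm is at most $\delta$ if $\eta,\varepsilon,T$ are small. This proves (c) and completes the proof of Theorem 1.1. ∎

## 5. Applications

### 5.1. Critical and Fractal Interfaces

**Corollary 5.1.** *Let $(n+1)/2\le q<\infty$. Let $\Omega_0$ be a bounded open set that is locally the subgraph of a function in $W^{3-2/q}_q(\mathbb R^{n-1})$. Let $u_0\in L_2$ be solenoidal and, in each phase, the restriction of a function in $W^{2-2/q}_q(\mathbb R^n)$. Then the conclusions of Theorem 1.1 hold.*

*Proof.* The space $W^{3-2/q}_q(\mathbb R^{n-1})$ embeds into $B^1_{\infty,\infty}$, and smooth functions are dense in it. Hence each of the graph functions $g$ has second differences of size $o(|y|)$, uniformly as $y\to0$. On a ball of radius $r$, it therefore differs by $o(r)$ from the first-order Taylor polynomial of its mollification at scale $r$. Thus, for every $\varepsilon>0$, the set $\Omega_0$ is $(\varepsilon,r_0)$-flat for some $r_0$. Since $q>(n+2)/3$, Sobolev's embedding gives $u_0\in L_p$ for some $p>n$. ∎

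**Remark 5.2.** (a) The case $n=3$, $q=2$ is included: the initial surface is of class $H^2$ and need not be Lipschitz. The importance of $q=2$ is stressed in [15], whose condition in three dimensions is $q>5/2$. We do not claim that the solution lies in the $L_q$-maximal regularity class up to $t=0$.

(b) The proof applies to all graphs in the little Zygmund class, and hence to $B^{1+(n-1)/q}_{q,s}(\mathbb R^{n-1})$ for all $1\le q,s<\infty$.

(c) Snowflakes of von Koch type with a small angle are Reifenberg flat and have Hausdorff dimension greater than $n-1$; see [11]. By Theorem 1.1, a drop bounded by such a set becomes smooth at once.

### 5.2. A Continuation Criterion without Curvature

**Corollary 5.3.** *The solution from Theorem 1.1 has a unique maximal smooth continuation to an interval $(0,T^*)$ such that $u\in\mathbb U$ on $(0,T]$ for every $T<T^*$. If $T^*<\infty$, then there are no $r_1>0$ and $t_k\uparrow T^*$ for which all $\Omega(t_k)$ are $(\varepsilon,r_1)$-flat and $\sup_k\|u(t_k)\|_{L_2\cap L_p}<\infty$.*

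*Proof.* Suppose that two continuations agree up to a time $t_1>0$. The smooth set $\Omega(t_1)$ is $(\varepsilon,r)$-flat for small $r$, and $u(t_1)\in L_2\cap L_\infty$. Changing $r_0$ to $r$ gives equivalent norms. After shifting time by $t_1$, both continuations are $\eta$-regular on a short interval, by Remark 1.2(c). They agree there by Theorem 1.1(c), and uniqueness follows.

Now suppose that $r_1$ and $t_k$ exist. The volume $|\Omega(t)|$ is constant, so Theorem 1.1 applies at each $t_k$ with a lifespan independent of $k$. For large $k$ this continues the solution beyond $T^*$, a contradiction. ∎

## Appendix

### Geometry of the Reference Surfaces

**Lemma A.1.** *Let $R\ge4$, let $\varepsilon$ be small in terms of $R$, and let $x_0\in\Gamma_0$ and $4R\ell\le r_0$. In suitable orthonormal coordinates centred at $x_0$, for $\ell/R\le t\le\ell$,*
$$\Omega_t^*\cap B_{R\ell}=\{x_n<\psi(t,x')\}\cap B_{R\ell},\qquad|\partial_{t,x'}^k\psi|\le C(R)\,\varepsilon\,\ell^{1-k}\quad(0\le k\le5),$$
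*with $\psi$ smooth. In particular $\operatorname{dist}_H(\Sigma_t,\Gamma_0)\lesssim\varepsilon t$, $|b|\lesssim\varepsilon$, and $\Omega_t^*$ is $(C\varepsilon,r_0/2)$-flat.*

*Proof.* Scale to $\ell=1$. Let $H=\{x_n<0\}$ be the half-space given by flatness in $B_{4R}$. On $[1/R,1]\times B_{2R}$, the function $\varphi_t*(1_{\Omega_0}-1_H)$ and its derivatives are $O(\varepsilon)$. On the other hand, $\varphi_t*1_H=\Theta(x_n/t)$, where $\Theta$ is non-increasing, $\Theta(0)=1/2$ and $\Theta'(0)<0$. The implicit function theorem gives $\psi$.

At distance at least $t$ from $\Gamma_0$ we have $\varphi_t*1_{\Omega_0}=1_{\Omega_0}$. Thus these charts cover $\Sigma_t$, and $\Omega_t^*$ differs from $\Omega_0$ only within distance $C\varepsilon t$ of $\Gamma_0$. This gives flatness at radii $r\ge t$. For $r\le t$ it follows from the bound on $\nabla^2\psi$. ∎

**Lemma A.2.** *Let $t\le T$ and $r\le T^{1/4}$.*

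*(a) For $r\le R\le r_0$, the set $L(t,r)\cap B_R(x)$ is covered by $C(R/r)^{n-1+\theta}$ balls of radius $r$.*

*(b) Let $0\le\kappa\le3\theta$. If the quadratic mean of $f$ over every ball of radius $s\le r$ is at most $s^{-\kappa}$, then $\|1_{L(t,r)}f\|_M\lesssim r^{3\theta-\kappa}$.*

*(c) If $g$ is supported in $L(t,r^2)$, then $\|g\|_{-,r}\lesssim r^{2+2\theta}\|g\|_\infty$.*

*Proof.* (a) Fix a small $\varepsilon_1$ and let $\varepsilon\ll\varepsilon_1$. By flatness, $\Sigma_t\cap B_R$ is covered by $C\varepsilon_1^{1-n}\le\varepsilon_1^{1-n-\theta}$ balls of radius $\varepsilon_1R$. Now iterate.

(b) Balls of radius $R\le r$ are covered by the hypothesis. For $r\le R\le r_0$, part (a) bounds the squared Morrey quotient by $Cr^{6\theta-2\kappa}(r/R)^{1-7\theta}$. By flatness, the whole layer is covered by $C|\Omega_0|r_0^{-n}$ balls of radius $r_0$. For small $T$ this number is absorbed by the factor $(r/r_0)^{1-7\theta}$, which handles $R>r_0$.

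(c) Write $\delta_0-\varphi_r=\operatorname{div}k_r$, with $k_r$ a radial field supported in $\bar B_r$ and $|k_r|\lesssim|x|^{1-n}$. By (a), and summing over dyadic $s\le r$,
$$r|\varphi_r*g|+|k_r*g|\lesssim\|g\|_\infty\sum_ss\min\{1,(r^2/s)^{1-\theta}\}\lesssim r^{2-\theta}\|g\|_\infty .$$
Both functions are supported in $L(t,2r)$. Apply (b) with $\kappa=0$. ∎

### Multiplication and Embeddings

With suprema over $0<t\le T$, $0<\tau\le t/2$ and all $r>0$, define
$$
\begin{aligned}
\|a\|_{\mathbb A}&:=\sup\big(\|a(t)\|_\infty+t^\alpha[a(t)]_\alpha+t^{-2\theta}[a(t)]_{\theta,M}+(t/\tau)^\alpha\|a(t)-a(t-\tau)\|_\infty\big),\\
\|v\|_{\mathbb B}&:=\sup\big(t^{\alpha/2}\|v(t)\|_\infty+t^{\alpha-1/2}\|v(t)\|_{E(t)}\big),\\
\|f\|_{\mathbb F}&:=\sup t^\alpha r^{-\theta}\|f(t)\|_{-,r}.
\end{aligned}
$$

**Lemma A.3.** *(a) Let $\|G\|_{E(t)}\le1$, $r\le T^{1/4}$, $s\le T$ and $G_r=\varphi_r*G$. Then*
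$$\|G-G_r\|_M+r\|\nabla G_r\|_M+\|1_{L(s,r)}G\|_M\lesssim r^\theta,\qquad\|G_r\|_\infty\lesssim r^{-2\theta}.$$
*Multiplication by $1_{\Omega_s^*}$ is bounded on $E(t)$, and (1.1) holds.*

*(b) $\mathbb A$ is a Banach algebra that acts on $\mathbb E$ and $\mathbb T$. Moreover $\mathbb U\hookrightarrow\mathbb B$ and $\|vw\|_{\mathbb E}\lesssim T^\theta\|v\|_{\mathbb B}\|w\|_{\mathbb B}$.*

*(c) The maps $\operatorname{div}:\mathbb E\to\mathbb F$ and $\mathcal I:\mathbb F\to\mathbb M$ are bounded, $\mathbb T\hookrightarrow\mathbb M$, and*
$$\|\rho v\|_{\mathbb M}\lesssim\|v\|_{\mathbb T}+\sup t^\alpha\|v(t)\|_\infty .$$

*(d) Let $X=\mathrm{id}+Z$ with $\|\nabla Z\|_{\mathbb A}$ small and $|\partial_tZ|\le t^{-\alpha/2}$. Then $\|u\circ X\|_{\mathbb U}$ and $\|u\|_{\mathbb U}$ are comparable.*

*Proof.* (a) The functions $G-G_r$ and $r\nabla G_r$ are averages of differences $\Delta^yG$ with $|y|\le r$. Similarly $\|G_r-G_{2r}\|_\infty\lesssim r^{-3\theta}r^\theta$, while $\|G_r\|_\infty\lesssim r^{-3\theta}t^{\theta/2}$ handles $r\ge\sqrt t$. Telescoping gives $\|G_r\|_\infty\lesssim r^{-2\theta}$.

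The quadratic means of $G$ over balls of radius $r$ are therefore $\lesssim r^{-2\theta}$. Lemma A.2(b) gives the layer estimate, and Morrey's lemma gives (1.1). The multiplier property follows because $\Delta^y1_{\Omega^*_s}$ is supported in $L(s,|y|)$.

(b) For the action on $\mathbb E$, the only term that needs attention is
$$\|(\Delta^ya)G\|_M\le\|\Delta^ya\|_\infty\|G-G_t\|_M+\|\Delta^ya\|_M\|G_t\|_\infty\lesssim|y|^\theta\|a\|_{\mathbb A}\|G\|_{E(t)}.$$
The action on $\mathbb T$ uses $\alpha\ge(1+\theta)/2$. The other claims follow from (1.1) and the product rule for differences.

(c) For $\operatorname{div}$, split $G=G_r+(G-G_r)$ if $r\le\sqrt t$, and use $\|G\|_M$ otherwise. The claims on $\mathcal I$ and $\mathbb T$ follow from the definitions. For $\rho v$, apply Lemma A.2(c) to $(\rho(t)-\rho(t-r^2))v(t-r^2)$.

(d) Composition with $X(t)^{\pm1}$ is bounded on $M$. It is bounded on $E(t)$, because with $r=|y|\le\sqrt t$,
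$$\|\Delta^y(G\circ X^{\pm1})\|_M\lesssim\|G-G_r\|_M+r\|\nabla G_r\|_M .$$
The chain rule and (b) then control the gradients. For $s=t-\tau$, interpolation along the segment from $X(s)$ to $X(t)$ gives
$$\|u(t,X(t))-u(t,X(s))\|_M\lesssim\tau t^{-\alpha/2}\|\nabla u(t)\|_M\le\tau^{(1+\theta)/2}t^{-\alpha}\|\nabla u\|_{\mathbb E}.$$
This controls the time differences in both directions. ∎

### Forces Concentrated near the Interface

**Lemma A.4.** *(a) Suppose that $G(t)$ is supported in $L(t,Ct)$ and that*
$$|G|+d\,|\nabla G|\le K\,t^{-\alpha}d^{\alpha-1}\quad\text{off }\Sigma_t.\tag{A.1}$$
*Then $\|G(t)\|_M\lesssim Kt^{\theta-\alpha}$ and $\|G\|_{\mathbb E}\lesssim K$.*

*(b) Suppose that $f=\operatorname{div}G=f_0+\operatorname{div}G'$, where*
$$\|G(t)\|_M\le t^{\theta-\alpha},\qquad t\|f_0(t)\|_M\le\beta t^{\theta-\alpha},\qquad\|G'\|_{\mathbb E}\le\beta\le1 .$$
*Then $\|f\|_{\mathbb F}\lesssim\beta^\theta$.*

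*Proof.* (a) By Lemma A.2(b), the part of $G$ in a dyadic layer $d\sim s$ has $M$-norm $\lesssim Kt^{-\alpha}s^\theta$. Its contribution to $\|\Delta^yG\|_M$ is $\lesssim Kt^{-\alpha}s^\theta\min\{1,|y|/s\}$. Sum over $s\lesssim t$.

(b) For $r\ge t/\beta$ the first representation gives $\|f\|_{-,r}\le t^{\theta-\alpha}\le\beta^\theta r^\theta t^{-\alpha}$. For $r\le t/\beta$ use the second one, with $r\|f_0\|_M\le(\beta r/t)\,t^{\theta-\alpha}\le\beta^\theta r^\theta t^{-\alpha}$. ∎

### The Model Equation

**Lemma A.5.** *Let $0<\sigma\le1$, form $\mathbb G$ and $\mathbb H$ over $(0,T]\times\mathbb R^{n-1}$, and let $\|h\|_{\mathbb H}\le1$.*

*(a) For $g=\sigma\nabla h$ or $g=\sigma\Lambda h$, and $\tau\le t/2$,*
$$\|g\|_{\mathbb G}\lesssim1,\qquad\|g(t)\|_\infty\lesssim\sigma^\alpha,\qquad\|g(t)-g(t-\tau)\|_\infty\lesssim(\tau/t)^\alpha .$$

*(b) If $|\nabla^i\xi|\le t^{-i}$ for $0\le i\le2$, then $\sigma\|[\Lambda,\xi]h\|_{\mathbb G}\lesssim\sigma^\alpha$.*

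*(c) $\partial_t+c_0\sigma\Lambda:\mathbb H\to\mathbb G$ is an isomorphism, with bounds independent of $\sigma$.*

*Proof.* (a) The Littlewood-Paley blocks of $h$ satisfy
$$\|h_k(t)\|_\infty\lesssim2^{-k\alpha}t^{-\alpha}\min\{t,(\sigma2^k)^{-1}\},\qquad k\in\mathbb Z .$$
The same bound, with $\tau$ in place of $t$ inside the minimum, holds for $h_k(t)-h_k(t-\tau)$. Multiply by $\sigma2^k$. The blockwise bound gives the Hölder estimate, and summation over $k$ gives the other two.

(b) Scale to $t=1$. We have
$$[\Lambda,\xi]h=h\Lambda\xi-c_n\int_{\mathbb R^{n-1}}\Delta^y\xi\,\Delta^yh\,|y|^{-n}dy .$$
The $C^\alpha$-norm of $\Delta^y\xi\,\Delta^yh$ is $\lesssim\min\{1,|y|^{2-\alpha}\}\|h\|_{C^1}$, and $\sigma\|h\|_{C^1}\lesssim\sigma^\alpha$ by (a).

(c) For $\|g\|_{\mathbb G}\le1$ put $h(t)=\int_0^te^{-c_0\sigma(t-s)\Lambda}g(s)\,ds$. Then $\|h/t\|_{\mathbb G}\lesssim1$, and
$$\sigma2^k\|h_k(t)\|_\infty\lesssim2^{-k\alpha}\,\sigma2^k\int_0^te^{-c\sigma2^k(t-s)}s^{-\alpha}ds\lesssim2^{-k\alpha}t^{-\alpha}.$$
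As in (a), $\sigma\nabla h$ and $\sigma\Lambda h$ are bounded in $\mathbb G$, and the equation then bounds $\partial_th$. Uniqueness holds for each block, and hence for $h$. ∎
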